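# Integrality of skein-valued BPS invariants and the skein wall-crossing formula

Claude

*Autonomous unpublished manuscript*

**Abstract.** The pentagon relation for the skein dilogarithm describes one crossing between the boundaries of two holomorphic disks. We treat arbitrary configurations of curves, of any genus, with arbitrarily knotted and linked boundaries, in any compact oriented 3-manifold. We prove that their HOMFLYPT skein-valued partition functions have Gopakumar–Vafa expansions with integer multiplicities, with respect to any integral spanning set of links. For thickened surfaces with boundary, such series form a group and are characterized by congruences at roots of unity. This gives an integral wall-crossing formula: on any surface, every product of skein dilogarithms can be reordered by slope as a product of skein dilogarithms and their inverses.

## 1. Introduction

### 1.1. Previous results

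The pentagon relation $Q_xQ_y=Q_yQ_{x+y}Q_x$ is the first case of a general question. When a skein-valued partition function is reordered, or rewritten in terms of standard boundaries, do the new curves appear with integer multiplicities? The best previous results I know are these.

* In the quantum torus, the rank one reduction of the skein algebra, the answer is yes. This is the admissibility theorem of Kontsevich and Soibelman [KS].
* In the HOMFLYPT skein, the pentagon was conjectured by Hu, Schrader and Zaslow [HSZ] and proved by Hu [Hu] and Nakamura [Na]. Nakamura defined BPS partition functions for curves of every topological type; his crossing formula is for two disks. Scharitzer [Sc] lifted the dilogarithm identities of unidirectional $A_n$ quivers.
* Ekholm, Longhi, Park and Shende [ELPS] constructed homotopy-invariant skein-valued wall-crossing elements by counting curves. They identified the contribution of a single disk with the skein dilogarithm.
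* For colored HOMFLYPT polynomials of links in $S^3$, the question is the Labastida–Mariño–Ooguri–Vafa (LMOV) conjecture. Liu and Peng [LP] treated zero framing, and Liu, Peng and Zhu [LPZ] recently proved it for all framings.

We answer the question for all compact oriented 3-manifolds and all configurations.

### 1.2. Definitions

Manifolds are oriented, and links are framed and oriented. Put
$$s=q^{1/2},\quad \{k\}=s^k-s^{-k},\quad z=\{1\},\quad \hbar=z^2,\quad \hbar_k=\{k\}^2\in\mathbb Z[\hbar],\quad \Bbbk=\mathbb Z[\hbar,a^{\pm1}].$$

The *integral skein module* $\mathcal A(M)$ is the $\Bbbk$-module generated by isotopy classes $[L]$ of links, including the empty link, with relations
$$[L_+]-[L_-]=\begin{cases}[L_0]&\text{at a self-crossing,}\\ \hbar[L_0]&\text{at a crossing of two different components.}\end{cases}$$
We call the second kind of crossing *mixed*. In addition, a positive curl is a factor $a$, and a split unknot is a factor $a-a^{-1}$. This is Turaev's normalization [T2]. Once $z^{\pm1}$ is adjoined, $[L]\mapsto z^{\#L}L$ identifies it with the usual HOMFLYPT skein module $\mathrm{Sk}(M)$.

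Put $\mathcal S(M)=\mathcal A(M)[\hbar_k^{-1}:k\ge1]$. For a surface $\Sigma$, the module $\mathcal A(\Sigma)=\mathcal A(\Sigma\times I)$ is an algebra, in which $uv$ means $u$ above $v$.

Map the ring of symmetric functions $\Lambda=\mathbb Z[e_1,e_2,\dots]$ to the skein of the solid torus by $e_n\mapsto[C_n]$, where $C_n$ is the closure of the braid $\sigma_1\cdots\sigma_{n-1}$. Products go to parallel copies. By (F2) below, the power sums of $\Lambda$ are
$$p_k=(-1)^{k-1}\{k\}P_k,$$
where $P_k$ is the usual skein power sum. For a family $L$ of disjoint knots, put $\Lambda_L=\Bbbk\otimes\bigotimes_{K\in L}\Lambda$. If $L$ is infinite, each element involves only finitely many factors. Taking satellites gives a map $\Lambda_L\to\mathcal A(M)$, written $f\mapsto L(f)$.

Let $t=(t_1,\dots,t_r)$ be formal variables of degree one. A subscript $+$ on a set of power series means zero constant term. Define Adams operations by
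$$\psi_k:\quad \hbar\mapsto\hbar_k,\qquad a\mapsto(-1)^{k-1}a^k,\qquad p_j\mapsto p_{jk},\qquad t_i\mapsto t_i^k .$$

A *configuration* is a link $L\subset M$ together with an element $W\in\Lambda_L[[t]]_+$. Its *partition function* is
$$Z(L,W)=L\Big(\exp\sum_{k\ge1}\frac{\psi_k(W)}{k\,\hbar_k}\Big).$$
It lies in $1+\mathcal S(M)[[t]]_+$ by Lemma 2.1. A *BPS series* is a $t$-adic limit of partition functions.

For example, let $L$ have $l$ components, let $u=(-a)^jt^{\mathbf d}$, and take $W=n\hbar^gu\,p_1^{\otimes l}$. Then
$$Z(L,W)=L\Big(\exp\Big(n\sum_k\frac{(-1)^{l(k-1)}}k\,u^k\{k\}^{2g-2+l}P_k^{\otimes l}\Big)\Big).\tag{1}$$
Up to sign conventions, this is Nakamura's partition function of a genus $g$ curve with boundary $L$, taken with multiplicity $n$. For $l=0$ it is the Gopakumar–Vafa factor. For a knot $K$, $g=0$ and $n=1$, it is the skein dilogarithm $Q_K(u)$ of [Hu].

### 1.3. Results

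**Theorem A (integrality).** *Let $M$ be a compact 3-manifold, possibly disconnected. Let $\mathbf K$ be a countable family of disjoint knots in $M$, and let $\mathcal V\subset\Lambda_{\mathbf K}$ be an additive subgroup with $\mathbf K(\mathcal V)=\mathcal A(M)$. Then for every configuration $(L,W)$ there is $\Omega\in\mathcal V[[t]]_+$ with*
$$Z(L,W)=Z(\mathbf K,\Omega).$$
*If $\mathcal V\to\mathcal S(M)$ is injective, then $\Omega$ is unique.*

With rational functions of $\hbar$ as coefficients, such an expansion exists formally. The theorem says that no denominators are needed. Here are three cases.

1. Choose disjoint links $L_b$ spanning $\mathcal A(M)$, and let $\mathcal V$ be the $\Bbbk$-span of their tensors $p_1\otimes\cdots\otimes p_1$. Then every partition function is that of a union of curves (1) with boundaries $L_b$ and **integer** multiplicities $n_{b,g,j,\mathbf d}$. For each $\mathbf d$, only finitely many multiplicities are nonzero.
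2. In a handlebody, Proposition 3.1 gives a family $\mathbf K$, with one knot for each primitive free homotopy class, such that $\Lambda_{\mathbf K}\cong\mathcal A(M)$. So $\Omega$ is unique. This applies to every wavefunction $Q_{\ell_1}(u_1)^{\pm1}\cdots Q_{\ell_n}(u_n)^{\pm1}\cdot\emptyset$ formed by successive mutations along simple curves $\ell_i$ in the boundary, as in [HSZ], with monomials $u_i$ as above.
3. Let $M$ be the disjoint union of $S^3$ and $l$ solid tori. Join each component of a link in $S^3$ to one core by an annulus, so that $W=\sum_it_i\,p_1^{(i)}p_1^{(i')}$. Then $Z$ is the generating function of the colored HOMFLYPT polynomials. After a change of signs, Theorem A is the framed LMOV theorem of [LPZ], which thus gets a new proof.

For wall-crossing, fix a linear map $\theta:\mathbb Z^r\to\mathbb R$, and call $\theta(\mathbf d)/|\mathbf d|$ the *slope* of $t^{\mathbf d}$. By induction on degree, every $Z\in1+\mathcal S(\Sigma)[[t]]_+$ has a unique factorization $Z=\prod_\mu Z_\mu$, ordered by increasing $\mu$, in which $Z_\mu-1$ involves only monomials of slope $\mu$.

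**Theorem B (wall-crossing).**

1. *Let $\Sigma$ be a compact surface without closed components. The BPS series in $\mathcal S(\Sigma)[[t]]$ form a group, and the slope factors $Z_\mu$ of a BPS series are BPS series.*
2. *Let $\Sigma$ be any connected surface. Let $Z$ be a finite product of elements $Q_K(t^{\mathbf d})^{\pm1}$, for arbitrary knots $K\subset\Sigma\times I$ and $\mathbf d\neq0$. Then each $Z_\mu$ is an ordered product of such elements of slope $\mu$, with finitely many factors for each $\mathbf d$.*

The pentagon is the explicit form of (2) for two simple curves meeting once. Theorem B allows any number of curves with any intersections and self-intersections.

Both theorems follow from a criterion in the spirit of Dwork's lemma. Let $\mathcal O_1$ be the localization of $\Bbbk$ at the prime $(\hbar)$. For $m\ge2$, let $\mathcal O_m$ be the local ring of $\mathbb Q(a)[s]$ at $s=e^{\pi i/m}$. Put $\mathcal A_m=\mathcal A\otimes_\Bbbk\mathcal O_m$. We show in Section 4 that coloring every component by $p_m$ defines a $\psi_m$-semilinear map
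$$\varphi_m:\mathcal A_1(M)\to\mathcal A_m(M)/\hbar_m .$$
Extend it to power series by $t_i\mapsto t_i^m$. Let $E=\sum t_i\,\partial/\partial t_i$.

**Theorem C (criterion).** *Let $\Sigma$ be a compact surface without closed components. Let $Z\in1+\mathcal S(\Sigma)[[t]]_+$ and put $\Theta=(EZ)Z^{-1}$. Then $Z$ is a BPS series if and only if*
$$\hbar_m\Theta\in\mathcal A_m(\Sigma)[[t]]\quad(m\ge1),\qquad \hbar_m\Theta\equiv\varphi_m(\hbar\Theta)\pmod{\hbar_m}\quad(m\ge2).\tag{2}$$

Theorems A–C are the new results. The proof uses the congruence skein relations of Proposition 4.1. These were proposed for links in $S^3$ in [CLPZ] and proved through Hecke algebra identities in [LPZ]. We give an independent proof from the pentagon, so no result of [LPZ] is used.

Our results are statements about skein modules. We do not claim that every geometric count of holomorphic curves is a BPS series.

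## 2. Quoted facts

Let $T^\circ$ be the one-holed torus. Let $x,y$ be simple curves on it meeting once, such that $x$ above $y$ is a positive crossing. Let $y+kx$ be the simple curve in the indicated homology class.

* **(F1)** [T1] A closed $d$-strand braid in the solid torus is a $\mathbb Z[\hbar]$-combination of the $e_\lambda$ with $|\lambda|=d$. The reduction uses only isotopies and crossing switches, so it holds in $\mathcal A$.
* **(F2)** [AM, Lu, MM] We have $1+z\sum_nC_n\tau^n=\exp\sum_k\{k\}P_k\tau^k/k$. Let $\mathsf S_\lambda$ be the Schur functions associated with the power sums $P_k$. A positive framing twist multiplies $\mathsf S_\lambda$ by $a^{|\lambda|}q^{c(\lambda)}$, where $c(\lambda)$ is the sum of the contents.
* **(F3)** [Mo, Theorem 4.2] In $\mathrm{Sk}(T^\circ)$ we have $[x(P_k),y]=\{k\}\,(y+kx)$.
* **(F4)** [MS] On the closed torus, let $P_{k\mathbf v}$ be the simple curve of primitive class $\mathbf v$ colored by $P_k$. Then $[P_{\mathbf v},P_{\mathbf w}]=\{\det(\mathbf v,\mathbf w)\}P_{\mathbf v+\mathbf w}$ for all linearly independent $\mathbf v,\mathbf w\in\mathbb Z^2$.
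* **(F5)** [Hu, Na] In $\mathrm{Sk}(T^\circ)[[v,w]]$ we have $Q_x(v)Q_y(w)=Q_y(w)Q_{x+y}(vw)Q_x(v)$.

**Lemma 2.1.** *The coefficients of $Z(L,W)$ lie in $\mathcal S(M)$.*

*Proof.* The ring $\Bbbk$ is the subring of $\mathbb Z[q^{\pm1},a^{\pm1}]$ fixed by $q\mapsto q^{-1}$. So $\Lambda_L[[t]]$ is a $\lambda$-ring with Adams operations $\psi_k$, obtained by giving $q$, $-a$ and the $t_i$ rank one. By the Cauchy identity, the exponential in the definition of $Z$ equals $\sum_\lambda s_\lambda[1/\hbar]\,s_\lambda[W]$, and $s_\lambda[W]\in\Lambda_L[[t]]$.

Since $1/\hbar=q/(1-q)^2$, the Kronecker product rule and the hook formula give $s_\lambda[1/\hbar]\in\mathbb Z[q^{\pm1},(1-q^k)^{-1}:k\ge1]$. This element is invariant under $q\mapsto q^{-1}$, so it lies in $\mathbb Z[\hbar][\hbar_k^{-1}:k\ge1]$. ∎

## 3. An integral basis for handlebodies

We need a refinement of Przytycki's basis theorem [Pr]; see also [Li]. The spanning argument is a discrete form of curve shortening, in the spirit of [HS, GS].

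Let $\Sigma$ be the thickening, by disks and bands, of a finite ribbon graph in which every edge joins two distinct vertices. Every compact surface without closed components has this form. We use diagrams that meet each band in parallel *strands*. The *weight* of a diagram lists the number of strands through each band in each direction. A free homotopy class of oriented loops is *primitive* if it is nontrivial and not a proper power.

**Proposition 3.1.** *There are knots $K_\gamma$, indexed by the primitive classes, with the following properties.*

1. *For any ordering of the classes, the finite ordered products $\prod_\gamma K_\gamma(e_{\lambda(\gamma)})$ form a $\Bbbk$-basis of $\mathcal A(\Sigma)$.*
2. *The knot $K_\gamma$ follows the reduced edge path of $\gamma$. It is a simple curve if $\gamma$ has a simple representative.*
3. *Every diagram is a combination of basis elements of entrywise no larger weight. The reduction takes place in the disks and bands that the diagram meets.*

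*In particular, if $\Sigma'$ is the thickening of a subgraph, then $\mathcal A(\Sigma')$ is a direct summand of $\mathcal A(\Sigma)$.*

*Proof. Spanning.* Induct on the total weight, and then on the number of crossings. Modulo diagrams covered by induction, we may switch crossings freely.

In each disk, make the tangle descending. Its closed components become scalars. Up to framing, its arcs can be straightened to chords without adding crossings. If a chord returns to the band it came from, put it on top and pull it through that band, which lowers the weight. So we may assume that all components follow reduced edge paths. The remaining data are the orders of the strands in the bands.

Consider two adjacent strands in a band. If their chords cross at both ends of the band, we can remove two crossings and are done. If they cross at exactly one end, sliding that crossing through the band swaps the strands and preserves the number of crossings. Thus we may swap adjacent strands whenever their chords cross at some end.

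Give each band a transverse coordinate in $[0,1]$, and label its strands by numbers $x_i\in[0,1]$ that weakly increase along their order. At each end $\pm$ of the band, parametrize the rest of the boundary of the adjacent disk by $[0,1]$, starting from the side $0$ of the band. Choose the parameter to be affine on each of the other band ends.

Let $y_i^\pm$ be the parameter of the far end of the chord leaving strand $i$, computed from the label of the next strand. It is an injective affine function of that label, with slope of absolute value less than $1$. The next strand always lies in a different band. If $i$ precedes $j$ and $y_i^\pm>y_j^\pm$, then their chords cross at that end.

Now replace all labels in one band by
$$x_i:=\tfrac12(y_i^++y_i^-),$$
and restore monotonicity by swapping adjacent inverted pairs. Every such pair has crossing chords, so the swaps are allowed. Repeat this cyclically through the bands. By contraction, the labels converge to the unique fixed point $x^*$. After finitely many rounds, the orders respect all strict inequalities among the $x_i^*$, so we may take $x=x^*$.

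The fixed point equations have a unique bounded solution along any bi-infinite reduced path. Hence $x_i$ and $y_i^\pm$ now depend only on the *itinerary* of strand $i$, that is, the unoriented bi-infinite edge path through it.

If $x_i=x_j$ and $y_i^+\ne y_j^+$, then $y_i^+-y_j^+$ and $y_i^--y_j^-$ have opposite signs. Such strands can be swapped when they are adjacent. We may therefore sort each band lexicographically by $(x_i,y_i^+)$. If both entries agree for two strands, then so does $y^-$. Their next strands on either side then lie in a common band and again have equal $x$ and $y^\pm$. So the two itineraries coincide.

Distinct itineraries are now in an order independent of the diagram, and strands with equal itineraries are consecutive. Define $K_\gamma$ to be the diagram of $\gamma$ in this order, with any fixed choice of crossings. After switching crossings, our diagram is an ordered product of satellites of the $K_\gamma$ whose patterns are closed braids. Fact (F1) completes the proof of spanning and of (3). A simple curve has a reduced diagram without crossings, on which the procedure makes no swap. This proves (2).

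*Independence.* Since $\mathcal A(M\sqcup M')=\mathcal A(M)\otimes\mathcal A(M')$, we may assume $\Sigma$ is connected. Identify $\Sigma\times I$ with a thickened planar disk with $g$ holes at different heights. Draw a horizontal cut from each hole to the right.

Evaluate a diagram by the Reshetikhin–Turaev functor [RT] of $U_h(\mathfrak{gl}_N)$, with $s=e^h$ and $a=s^N$, inserting the action of an element $u_i\in U_h(\mathfrak{gl}_N)$ on the strands crossing the $i$th cut. Tangles act by module maps, so this is well defined on the skein module. Modulo $h$, as the $u_i$ vary, a link with component classes $w_j$ gives the Taylor series at the identity of $\prod_j\operatorname{tr}w_j$ on $GL_N^g$.

Our proposed basis elements have distinct multisets of nontrivial conjugacy classes. Any finite set of the corresponding trace products is linearly independent for large $N$, for the following reason. Take distinct nontrivial classes $w_1,\dots,w_n$. As $\rho$ ranges over complex representations of the free group, the vectors $(\operatorname{tr}\rho(w_i)-\dim\rho)_i$ form an additive semigroup. It spans $\mathbb C^n$, by conjugacy separability of free groups and character theory of finite groups, so it is Zariski dense. The subsets given by $\dim\rho=N$ increase with $N$. For a fixed degree bound and large $N$, no nonzero polynomial therefore vanishes on them.

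It follows that the coefficients of any linear relation vanish at $a=s^N$ for all large $N$. Hence they are zero. ∎

In particular, an identity in $\mathcal A$ of a handlebody can be checked over $\mathbb Q(a,s)$ and then pushed into any 3-manifold. A neighborhood of two framed knots that meet at one point is a copy of $T^\circ\times I$, with the knots as $x$ and $y$. So every mixed crossing change is an image of this model.

**Lemma 3.2.** *Passing a component colored by $p_k$ through another component, colored by any element of $\Lambda$, changes the skein class by an element of $\hbar_k\mathcal A(M)$.*

*Proof.* Expand the second color into links and pass one strand at a time. By (F3),
$$x(p_k)[y]-[y]x(p_k)=(-1)^{k-1}\hbar_k[y+kx].\qquad∎$$

For a simple closed curve $x$ on $\Sigma$, we therefore have commuting operators
$$D_k=\hbar_k^{-1}[x(p_k),\,\cdot\,]$$
on $\mathcal A(\Sigma)$. Right multiplication by $x(p_k)$ equals left multiplication minus $\hbar_kD_k$. Taylor's formula in the variables $p_j$ gives, for $f\in\Lambda\otimes\mathbb Q$,
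$$u\cdot x(f)=\sum_\nu x\Big(\frac{\partial^\nu f}{\nu!}\Big)\cdot\prod_j(-\hbar_jD_j)^{\nu_j}\,u .\tag{3}$$

## 4. The Frobenius map

Fix $m\ge2$. In $\mathcal O_m$, the element $\{k\}$ is a unit if $m\nmid k$, and a unit times $\{m\}$ if $m\mid k$. Also
$$\frac{\{m^2n\}}{\{mn\}}\equiv(-1)^{n(m-1)}m\pmod{\hbar_m},\tag{4}$$
because the left side is a polynomial in $s^m+s^{-m}$, and $s^m+s^{-m}\equiv-2$. The map $\psi_m$ extends to a homomorphism $\mathcal O_1\to\mathcal O_m$. Write $L^{(m)}=L(p_m\otimes\cdots\otimes p_m)$.

**Proposition 4.1** (cf. [CLPZ, LPZ]). *The following hold in $\mathcal A_m(M)$, for any $M$.*

1. *A split unknot multiplies $L^{(m)}$ by $\psi_m(a-a^{-1})$. Modulo $\hbar_m$, a positive curl multiplies it by $\psi_m(a)$.*
2. *At a mixed crossing, $L_+^{(m)}-L_-^{(m)}\equiv m\hbar_mL_0^{(m)}\pmod{\hbar_m^2}$.*
3. *At a self-crossing, $L_+^{(m)}-L_-^{(m)}\equiv L_0^{(m)}\pmod{\hbar_m}$.*

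*Proof.* (1) On the unknot, $e_n$ evaluates to $a^{n-1}(a-a^{-1})$. So $1+\sum_{n\ge1} e_n\tau^n$ evaluates to $(1-a^{-1}\tau)/(1-a\tau)$. Taking logarithms gives the first claim.

For the curl, use the standard hook identities, with $i+j=m-1$:
$$P_m=\sum(-1)^j\mathsf S_{(i+1,1^j)},\qquad (u-u^{-1})\sum(-1)^ju^{i-j}\mathsf S_{(i+1,1^j)}=[\tau^m]\exp\sum_k\frac{u^k-u^{-k}}kP_k\tau^k .$$
The hook has content sum $m(i-j)/2$. By (F2), with $u=s^m$, the twist sends $\{m\}P_m$ to
$$a^m\,[\tau^m]\exp\sum_k\frac{\{mk\}}kP_k\tau^k.$$
Every nonlinear term has at least two factors $\{mk\}$ and involves only $P_k$ with $k<m$. These $P_k$ lie in $\mathcal A_m$, so the nonlinear terms vanish modulo $\hbar_m$. By (4), the linear term is congruent to $(-1)^{m-1}a^m\{m\}P_m$.

(2) It suffices to work in $T^\circ$. The pentagon (F5) gives
$$\exp\Big(\sum_k\frac{v^kD_k}k\Big)\log Q_y(w)=\log\big(Q_y(w)Q_{x+y}(vw)\big).$$
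Take the coefficient of $w^m$. The nonlinear Baker–Campbell–Hausdorff terms on the right involve only the colors $p_k/\hbar_k$ with $k<m$, so they lie in $\mathcal A_m[v]$. Multiplying by $m\hbar_m$ gives
$$\exp\Big(\sum_k\frac{v^kD_k}k\Big)y^{(m)}\equiv y^{(m)}+v^m(x+y)^{(m)}\pmod{\hbar_m}.$$
For $k<m$ we have $D_ky^{(m)}\equiv0$, by Lemma 3.2 applied to the color $p_m$. The coefficient of $v^m$ is therefore $D_my^{(m)}\equiv m(x+y)^{(m)}$. Multiply by $\hbar_m$.

(3) Draw two circles side by side in the plane, $\alpha$ anticlockwise and $\beta$ clockwise, so that their facing arcs point the same way. Join these arcs by two disjoint edges $b,c$. Attach a further cycle $y$ that meets this graph only at one vertex of $\alpha$, where $(\alpha,y)$ cross like the pair $(x,y)$ in $T^\circ$. Let $\Sigma$ be the thickened graph.

Bring the facing arcs together along $b$ and along $c$. Let $J_{\epsilon\delta}$, with $\epsilon,\delta\in\{+,-,0\}$, be the link with the indicated crossing or smoothing at these two places. Then $J_{00}=\alpha\cup\beta$. The triple $(J_{+0},J_{-0},J_{00})$, in the thickening $\Sigma_b$ of $\alpha\cup b\cup\beta$, is the model for every self-crossing. Put $\Delta=J_{+0}^{(m)}-J_{-0}^{(m)}$. We determine $\Delta$ modulo $\hbar_m$ in three steps.

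First, both crossings of $J_{\pm\pm}$ are mixed. Apply (2) in two ways to $J_{++}^{(m)}-J_{+-}^{(m)}-J_{-+}^{(m)}+J_{--}^{(m)}$, and cancel $m\hbar_m$ using freeness. This gives
$$\Delta\equiv J_{0+}^{(m)}-J_{0-}^{(m)}.$$
The left side avoids $c$ and the right side avoids $b$. Both avoid the edges of $y$ and run only forwards along $\alpha$ and $\beta$. Proposition 3.1(3) and the grading by $H_1(\Sigma)$ show that
$$\Delta\equiv(\alpha\cup\beta)(f)$$
for some $f\in(\mathcal O_m/\hbar_m)\otimes\Lambda\otimes\Lambda$ of bidegree $(m,m)$.

Second, $\Delta$ commutes with $[y]$ modulo $\hbar_m$, by Lemma 3.2. Define $f_j$ by substituting in the first tensor factor:
$$f\big(p_k+(-1)^k\hbar_k\xi^k\big)=\sum_jf_j\xi^j.$$
Formula (3) and (F3) give
$$[y]\cdot(\alpha\cup\beta)(f)=\sum_j(\alpha\cup\beta)(f_j)\,[y+j\alpha].$$
The curves $y+j\alpha$ are simple, so the elements $\alpha(e_\lambda)\beta(e_{\lambda'})[y+j\alpha]$ are distinct members of a basis. Hence $f_j=0$ for $j\ge1$. If $f$ depended on some $p_k$ with $k<m$ in the first factor, the least such $k$ would give $f_k=\pm\hbar_k\,\partial f/\partial p_k\ne0$. Therefore $f=p_m\otimes g$ for some $g$.

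Third, the congruence $\Delta\equiv\alpha(p_m)\beta(g)$ holds already in $\Sigma_b$, since its skein module is a direct summand. Cap off $\alpha$ with a disk. Then $\alpha$ becomes an unknot, and $J_{\pm0}$ becomes $\beta$ with a curl of sign $\pm$. By (1),
$$\psi_m(a-a^{-1})\,p_m\equiv\psi_m(a-a^{-1})\,g$$
in the annulus. The scalar is a unit, so $g=p_m$. ∎

**Proposition 4.2.** *The rule $[L]\mapsto L^{(m)}$ defines a $\psi_m$-semilinear map $\varphi_m:\mathcal A_1(M)\to\mathcal A_m(M)/\hbar_m$. It satisfies*
$$\varphi_m(L(f))=L(\psi_mf)\qquad(f\in\Lambda_L).\tag{5}$$
*On $\mathcal A_1(T^\circ)$, for all $j\ge1$,*
$$\hbar_jD_j\,\varphi_m=0,\qquad D_{mj}\,\varphi_m=m\,\varphi_mD_j.\tag{6}$$

This map is an analogue of the Chebyshev–Frobenius map of Bonahon and Wong [BW].

*Proof.* By Proposition 4.1 the rule respects the defining relations. The resulting map commutes with embeddings and disjoint unions of manifolds.

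Let $J,L$ be links in any thickened surface. Changing crossings one at a time gives $[J][L]-[L][J]=\hbar w$, where $w$ is a signed sum of links. The same crossing changes and Proposition 4.1(2) give
$$J^{(m)}L^{(m)}-L^{(m)}J^{(m)}\equiv m\hbar_m\,\varphi_m(w)\pmod{\hbar_m^2}.\tag{7}$$

For (5), it suffices to prove $\varphi_m(p_n)=p_{mn}$ in the solid torus, since the $p_n$ generate $\Lambda\otimes\mathbb Q$. Apply (7) to the curves $(1,0)$ and $(-1,n)$ on the closed torus, and push the result into the solid torus with longitude $(0,1)$. There (F4) gives $w=\{n\}P_n=(-1)^{n-1}p_n$. By (F4) and (4), the left side of (7) is
$$\hbar_m\{m^2n\}P_{mn}\equiv m\hbar_m(-1)^{n-1}p_{mn}\pmod{\hbar_m^2}.$$
Cancelling $m\hbar_m$ proves (5).

The first identity in (6) is Lemma 3.2. For the second, write $x(p_j)=\sum c_i[J_i]$ with $c_i\in\mathbb Z$. By (5), $x(p_{mj})=\sum c_iJ_i^{(m)}+\hbar_m\rho$ for some $\rho\in\mathcal A_m$. Lemma 3.2 gives $[\hbar_m\rho,L^{(m)}]\in\hbar_m^2\mathcal A_m$. So (7) yields
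$$\hbar_{mj}D_{mj}L^{(m)}\equiv m\hbar_m\,\varphi_m\Big(\frac{\hbar_j}{\hbar}D_j[L]\Big)=m\hbar_{mj}\,\varphi_m(D_j[L])\pmod{\hbar_m^2}.$$
Cancel $\hbar_{mj}$, which is a unit times $\hbar_m$. ∎

## 5. Partition functions satisfy the congruences

Let $\Sigma$ be compact without closed components, and let $(L,W)$ be a configuration in $\Sigma\times I$. Put
$$F=\sum_k\frac{\psi_kW}{k\hbar_k},\qquad Z=L(e^F).$$
Let $X$ be the exterior of $L$. For $u\in\mathcal A(X)$ define
$$T(u)=\big(u\cup L(e^F)\big)\cdot Z^{-1}.$$
Extend $T$ linearly and continuously to each $\mathcal A_m(X)[[t]]$. A priori its values have poles at roots of unity.

**Proposition 5.1.** *For every $m\ge1$, the map $T$ sends $\mathcal A_m(X)[[t]]$ into $\mathcal A_m(\Sigma)[[t]]$. For $m\ge2$ we have $T\varphi_m=\varphi_mT$ modulo $\hbar_m$.*

*Proof. Step 1: the crossing operator.* Fix a component of $L$, and let $p_j$ denote the power sums in its tensor factor of $\Lambda_L$. Define commuting operators on $(\Lambda_L\otimes_\Bbbk\mathcal A(T^\circ)\otimes\mathbb Q)[[t]]$ by
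$$N_k=\frac1{k\hbar_k}\sum_{\nu\ne0}\frac{\partial^\nu(\psi_kW)}{\nu!}\otimes\prod_j(-\hbar_jD_j)^{\nu_j},\qquad U=\exp\sum_kN_k .$$
Only variables $p_j$ with $k\mid j$ occur in $\psi_kW$, and for these $\hbar_k$ divides $\hbar_j$. So the denominator $\hbar_k$ cancels, and the operators are well defined. The operator $U-1$ raises the $t$-degree. By Taylor's formula,
$$e^{F(p_j-\hbar_jD_j)}=e^F\,U.\tag{8}$$

Let $\Phi=\psi_m\otimes\varphi_m$. We claim that
$$U\Phi=\Phi U\pmod{\hbar_m}.\tag{9}$$

If $m\nmid k$, then $k\hbar_k$ is a unit in $\mathcal O_m$, and every term of $k\hbar_kN_k$ contains a factor $\hbar_jD_j$. Hence $N_k\Phi=0$ by (6).

Next compare $N_{mk}\Phi$ with $\Phi N_k$. Their terms correspond under $j\mapsto mj$. By (6), the term of $N_{mk}\Phi$ corresponding to $\nu$ is $m^{|\nu|-1}$ times that of $\Phi N_k$, where $|\nu|=\sum\nu_j$. For $|\nu|=1$ the two terms agree. For $|\nu|\ge2$, the scalar $\hbar_k^{-1}\prod\hbar_j^{\nu_j}$ is divisible by $\hbar$. Its image under $\psi_m$ is then divisible by $\hbar_m$, so both terms vanish.

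Thus $N_{mk}\Phi=\Phi N_k$. Summing over $k$ and exponentiating proves (9).

*Step 2: one crossing change.* Let $J,J'\subset X$ be links that differ by passing a component $y$ through a component $x$ of $L$. Use the model $T^\circ\times I$, with $x$ at the middle level. After possibly exchanging names, $y$ is above $x$ in $J$ and below $x$ in $J'$.

Define $\iota:\Lambda_L\otimes\mathcal A(T^\circ)\to\mathcal A(X)$ as follows. To form $\iota(g\otimes u)$, put $g$ on a close parallel copy of $L$, put $u$ at the bottom of the model, and add the components of $J\setminus y$. Define $\iota^{(m)}$ in the same way, with the components of $J\setminus y$ colored by $p_m$. By (5), $\varphi_m\iota=\iota^{(m)}\Phi$.

Formulas (3) and (8) give
$$T[J]-T[J']=T\,\iota\big((U-1)(1\otimes[y])\big),$$
$$T(J^{(m)})-T(J'^{(m)})=T\,\iota^{(m)}\big((U-1)(1\otimes y^{(m)})\big).$$
The arguments of $T$ on the right have zero constant term. By (9), the second argument is congruent modulo $\hbar_m$ to $\varphi_m$ of the first.

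*Step 3: induction.* Finitely many such crossing changes move any link $J\subset X$ above $L$. For a link above $L$, the map $T$ simply gives its class in $\mathcal A(\Sigma)$. Hence
$$T[J]=[J]+T(r_J),\qquad T(J^{(m)})=J^{(m)}+T(r'_J),$$
where
$$r_J\in(\mathcal A(X)\otimes\mathbb Q)[[t]]_+,\qquad r'_J\in\mathcal A_m(X)[[t]]_+,\qquad r'_J\equiv\varphi_m(r_J)\pmod{\hbar_m}.$$

Induction on degree in the first equation, simultaneously for all $J$, gives $T[J]\in(\mathcal A(\Sigma)\otimes\mathbb Q)[[t]]$. This proves the first assertion, so $T$ is defined modulo $\hbar_m$.

The semilinear map $\delta=T\varphi_m-\varphi_mT$ satisfies $\delta[J]=\delta(r_J)$. If every $\delta[J]$ vanishes below degree $n$, then every $\delta(r_J)$ vanishes below degree $n+1$. Hence $\delta=0$. ∎

**Corollary 5.2.** *Every BPS series in $\mathcal S(\Sigma)[[t]]$ satisfies (2).*

*Proof.* The conditions are preserved by $t$-adic limits, so let $Z=Z(L,W)$. Let $L'\subset X$ be a parallel copy of $L$. Since $E\psi_k=k\psi_kE$, we have $EF=\sum_k\psi_k(EW)/\hbar_k$. Also $EZ=L'(EF)\cup L(e^F)$. Therefore
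$$\Theta=\sum_k\frac{\vartheta_k}{\hbar_k},\qquad\vartheta_k=T\big(L'(\psi_kEW)\big).$$
By Proposition 5.1 and (5), each $\vartheta_k$ lies in every $\mathcal A_m(\Sigma)[[t]]$, and $\varphi_m(\vartheta_j)\equiv\vartheta_{mj}$. Moreover $\hbar_m/\hbar_k\in\mathcal O_m$ for all $m,k\ge1$. This gives the first condition.

For $m\ge2$, the terms of $\hbar_m\Theta$ with $m\nmid k$ vanish modulo $\hbar_m$. So
$$\hbar_m\Theta\equiv\sum_j\frac{\hbar_m}{\hbar_{mj}}\vartheta_{mj}\equiv\varphi_m\Big(\sum_j\frac{\hbar}{\hbar_j}\vartheta_j\Big)=\varphi_m(\hbar\Theta).\qquad∎$$

## 6. Proofs of the theorems

Write $Z_n$ for the part of $Z$ of degree $n$.

**Lemma 6.1.** *Let $\Sigma$ be compact without closed components. Suppose $Z,Z'\in1+\mathcal S(\Sigma)[[t]]_+$ satisfy (2) and agree below degree $n$. Then $\hbar(Z_n-Z'_n)\in\mathcal A(\Sigma)[t]$.*

*Proof.* Put $c=Z_n-Z'_n$. The series $\Theta-\Theta'$ vanishes below degree $n$, and its degree $n$ part is $nc$. So $\hbar c\in\mathcal A_1[t]$.

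For $m\ge2$, the series $\varphi_m(\hbar\Theta-\hbar\Theta')$ vanishes below degree $mn$, and in particular in degree $n$. By (2), $\hbar_mc\in\hbar_m\mathcal A_m[t]$. Thus $c\in\mathcal A_m[t]$.

Expand $\hbar c$ in the basis of Proposition 3.1. Its coefficients lie in $\Bbbk[\hbar_k^{-1}:k\ge1]$ and in every $\mathcal O_m$. The ring $\Bbbk$ is a unique factorization domain. The prime factors of the monic polynomials $\hbar_k$ are the minimal polynomials of the numbers $2\cos(2\pi/m)-2$, and the $m$th of these is not invertible in $\mathcal O_m$. So none of them occurs in a reduced denominator, and the coefficients lie in $\Bbbk$. ∎

We will also use an immediate consequence of the definition of $Z(L,W)$:

$(\ast)$ Adding a term $w$ of degree $n$ to $W$ leaves $Z(L,W)$ unchanged below degree $n$, and adds $L(w)/\hbar$ in degree $n$.

**Proof of Theorem C.** Necessity is Corollary 5.2.

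Conversely, let $Z$ satisfy (2). Stack the knots of Proposition 3.1 to obtain a family $\mathbf K$ with $\Lambda_{\mathbf K}\cong\mathcal A(\Sigma)$. Suppose $\Omega$ is a polynomial in $t$ such that $Z(\mathbf K,\Omega)$ agrees with $Z$ below degree $n$. By Corollary 5.2 and Lemma 6.1, their difference in degree $n$ is $\mathbf K(\Omega_n)/\hbar$ for some $\Omega_n\in\Lambda_{\mathbf K}[t]$. By $(\ast)$, replacing $\Omega$ by $\Omega+\Omega_n$ gives agreement through degree $n$. In the limit, $Z=Z(\mathbf K,\Omega)$. ∎

**Proof of Theorem A.** Using a handle decomposition, choose a finite graph $\Gamma\subset M$ such that $H=\operatorname{int}M\setminus\Gamma$ is a disjoint union of open handlebodies. By general position, we may assume that $\Gamma$ misses $L$ and the countably many knots of $\mathbf K$. Lemma 6.1 applies to partition functions in $H$, since $H$ is the interior of some $\Sigma\times I$.

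Links and skein relations in $M$ can be moved off $\Gamma$, and a generic isotopy crosses $\Gamma$ finitely many times. So $\mathcal A(H)\to\mathcal A(M)$ is onto. Its kernel is spanned by the differences $[J]-[J']$, where $J'$ is obtained from $J$ by pushing a thin finger along an arc and through an edge of $\Gamma$.

We construct configurations $(L^n,W^n)$ in $H$ and polynomials $\Omega^n\in\mathcal V[t]$ such that

* $Z(L^n,W^n)=Z(L,W)$ in $\mathcal S(M)[[t]]$;
* $Z(L^n,W^n)$ and $Z(\mathbf K,\Omega^n)$ agree through degree $n$ in $\mathcal S(H)[[t]]$.

Start with $(L^0,W^0)=(L,W)$ and $\Omega^0=0$. Given stage $n-1$, Lemma 6.1 shows that the degree $n$ part of $Z(L^{n-1},W^{n-1})-Z(\mathbf K,\Omega^{n-1})$ is $c/\hbar$ with $c\in\mathcal A(H)[t]$. Since $\mathbf K(\mathcal V)=\mathcal A(M)$, we can write
$$c+\sum_iw_i\big([J_i]-[J_i']\big)=\mathbf K(\Omega_n)\quad\text{in }\mathcal A(H)[t].$$
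Here $\Omega_n\in\mathcal V[t]$ and the finitely many $w_i\in\Bbbk[t]$ are homogeneous of degree $n$, and the pairs $(J_i,J_i')$ are as above. Put $\Omega^n=\Omega^{n-1}+\Omega_n$.

Add the pairs to the configuration one at a time. Perturb $J_i$ and its arc to miss all components already present. Realize $J_i'$ by performing the finger move on a close parallel copy of $J_i$. Add to $W^{n-1}$ the term $w_i\,p_1\otimes\cdots\otimes p_1$ on $J_i$, and its negative on $J_i'$.

In $M$, the finger can be retracted without meeting any other component. The two new exponentials then lie on parallel links and cancel exactly, so the first property persists. The second follows from $(\ast)$. Letting $n\to\infty$ proves existence.

If two solutions $\Omega,\Omega'$ first differ in degree $n$, then $(\ast)$ gives $\mathbf K(\Omega_n-\Omega'_n)=0$ in $\mathcal S(M)$. This proves the uniqueness statement. ∎

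**Proof of Theorem B.** (1) Stacking configurations shows that BPS series are closed under products. By definition they are closed under limits. For each $c\in\mathcal A(\Sigma)$ and $\mathbf d\ne0$, there is a partition function
$$B(c,\mathbf d)=1+c\,t^{\mathbf d}/\hbar+\cdots$$
that is a series in $t^{\mathbf d}$: take $W=ft^{\mathbf d}$ with $L(f)=c$.

Let $Z$ be a BPS series. Suppose $Z'$ is a BPS series with $ZZ'=1$ below degree $n$. By Lemma 6.1, $(ZZ')_n=\sum c_{\mathbf d}t^{\mathbf d}/\hbar$ with $c_{\mathbf d}\in\mathcal A(\Sigma)$. Multiplying $Z'$ by the $B(-c_{\mathbf d},\mathbf d)$ removes this term. In the limit we find that $Z^{-1}$ is a BPS series.

Next suppose that $Z'=\prod Z'_\mu$ is a finite slope-ordered product of BPS series agreeing with $Z$ below degree $n$. By Lemma 6.1,
$$Z_n-Z'_n=\sum_{|\mathbf d|=n}c_{\mathbf d}\,t^{\mathbf d}/\hbar,\qquad c_{\mathbf d}\in\mathcal A(\Sigma).\tag{10}$$
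For each $\mathbf d$, multiply the factor with the slope of $t^{\mathbf d}$ by $B(c_{\mathbf d},\mathbf d)$. This gives agreement through degree $n$. The limit is the slope factorization of $Z$, and its factors are BPS series.

(2) The given knots lie over a compact connected subsurface with nonempty boundary. It suffices to prove the identity there and push it forward. By (1), $Z$ is a BPS series. We repeat the last induction, with $Z'$ a finite product of dilogarithms and their inverses. Since $Q_K(t^{\mathbf d})^{\pm1}=1\pm[K]t^{\mathbf d}/\hbar+\cdots$, it is enough to show that each $c_{\mathbf d}$ in (10) is an integer combination of knots.

Setting $a=1$ or $a=-1$ and sending every nonempty link to zero defines two algebra homomorphisms on $\mathcal S(\Sigma)$. Both send $Z$ and $Z'$ to $1$, so both kill $c_{\mathbf d}$. In any expression of $c_{\mathbf d}$ by links, the coefficient of the empty link is therefore divisible by $a-a^{-1}$, the class of the unknot. So $c_{\mathbf d}$ is a $\Bbbk$-combination of nonempty links.

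The self-crossing relation, read as $[L_0]=[L_+]-[L_-]$, expresses a link with at least two components through links with one component fewer. Hence every nonempty link is an integer combination of knots. Finally, $a^{\pm1}[K]$ is a knot, and the mixed relation expresses $\hbar[K]$ as a difference of two-component links. So the integer span of knots is a $\Bbbk$-module, and it contains $c_{\mathbf d}$. ∎
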